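\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rk}{\medskip\noindent{\em Remark.} }
\newcommand{\Def}{\medskip\noindent{\em Definition.} }

\title{\sc Ricci-Flat Bounces for Calabi--Yau and $G_2$ Compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge4$ we construct complete Ricci-flat manifolds which are asymptotic to $\R^d\times X$ but are not products. Here $X$ is the K3 surface, a Calabi--Yau threefold obtained by doubling, or a twisted connected sum $G_2$-manifold, and its metric ranges over an open subset of the moduli space. These are analogues, for simply connected compactifications, of the instanton by which Witten showed that the Kaluza--Klein vacuum is unstable.
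\end{abstract}

A Kaluza--Klein vacuum is the product of $d$-dimensional Minkowski space with a closed Ricci-flat manifold $X$. Its time-symmetric excitations are complete manifolds of nonnegative scalar curvature with an end asymptotic to $\R^{d-1}\times X$. Up to a positive factor, their energy is
\begin{equation}\label{mass}
m(g)=\lim_{a\to\infty}\int_{S_a\times X}(\partial_ig_{ij}-\partial_jg_{bb})\,{*dx_j}\,dvol(X),
\end{equation}
where $i,j$ are Euclidean indices and $b$ runs over all directions. For the compactifications used in string theory, Dai \cite{D}, motivated by \cite{HHM}, proved the following.

\begin{theo}[Dai]\label{dai}
Let $X$ be closed and simply connected with a parallel spinor, and let $d\ge4$. A complete spin manifold of nonnegative scalar curvature, asymptotic to $\R^{d-1}\times X$ of order greater than $(d-3)/2$, has $m\ge0$, with equality only for the product.
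\end{theo}

For $X=S^1$, Witten \cite{Wi} had shown that the vacuum decays unless fermions forbid it. The decay is mediated by an exact solution of the Riemannian Einstein equation, the Schwarzschild metric, whose equatorial slice is a second state of zero energy. This solution uses the circle factor in an essential way. It is natural to ask whether a simply connected Calabi--Yau or $G_2$ vacuum, which has no circle factor and no Killing field, can have such a solution.

\Def A {\em bounce} for $(X,g_X)$ in dimension $d$ is a complete Ricci-flat manifold $(M,g)$ with an isometric action of $O(d)$, not isometric to $\R^d\times X$, with the following end. Outside a compact set, $M$ is equivariantly diffeomorphic to the product of $X$ with the exterior of a ball in $\R^d$, and $g=|dx|^2+g_X+h$ with
\begin{equation}\label{decay}
\nabla^ih=O(|x|^{-\sigma}),\qquad \nabla^i\partial_xh=O(|x|^{-\sigma-1}),\qquad i\le2,
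\end{equation}
for some $\sigma>d-\frac52$.

\medskip
We prove that bounces exist.

\begin{theo}\label{main}
Let $d\ge4$, and let $X$ be one of the following:
\begin{itemize}
\item[(a)] the K3 surface;
\item[(b)] a Calabi--Yau threefold obtained by the doubling construction \cite{DY};
\item[(c)] a simply connected twisted connected sum $G_2$-manifold \cite{Ko,CHNP}.
\end{itemize}
There is a nonempty open set of Ricci-flat metrics on $X$, of holonomy $SU(2)$, $SU(3)$, $G_2$ respectively, each of which has a bounce in dimension $d$. The bounce is simply connected, is not spin, and its Lichnerowicz Laplacian has a negative direction.
\end{theo}

\Rk For $d=4$, cases (b) and (c) are the ten and eleven dimensional compactifications of string theory and M-theory. No symmetry of $X$ is assumed. The equatorial slice of the bounce has zero energy (Section 6). So in pure gravity these vacua have the same kind of decay channel as Witten's, and it is the requirement of a spin structure that excludes it.

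\medskip
To our knowledge, no bounce was known for a simply connected $X$. The closest work is that of Garc\'ia Etxebarria, Montero, Sousa and Valenzuela \cite{GMSV}. By matched approximations and numerics they obtain bubbles for $T^3$, after adding a Gauss--Bonnet term, and for a flat quotient of it, and they raise the Calabi--Yau and seven dimensional cases. Schwarzschild solutions localized on a flat extra circle appear in \cite{My,Br}. Black hole metrics occur as local models for compact Einstein manifolds in \cite{An,Oz}.

We insert a Schwarzschild metric into a long neck of $X$. It can slide along the neck, and this obstructs the gluing. We compute the obstruction and find that both ends of the neck attract the bubble, so that there is a position of equilibrium. The scheme of solving modulo a substitute cokernel and then balancing is that of Kapouleas \cite{Ka}. The parallel spinor of $X$ supplies the estimates which are uniform in the length of the neck.

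\section{Special holonomy manifolds with a long neck}

We write $\Delta=\operatorname{div}\nabla$, $\delta=-\operatorname{div}$, $\delta^*\xi=\frac12L_\xi g$ and $\cB=\delta+\frac12d\tr$. The Lichnerowicz Laplacian $\Delta_L$ equals $\nabla^*\nabla-2\mathring R$ on a Ricci-flat manifold, and the linearization of $\Ric$ is $\frac12\Delta_L-\delta^*\cB$.

Let $Y$ be a closed connected manifold with a parallel spinor, and let $S^1$ be a circle of length $\ell$ with arclength $\theta$. Let $X_\pm$ be complete Ricci-flat manifolds with one end $[0,\infty)\times S^1\times Y$, on which the metric converges to $ds^2+d\theta^2+g_Y$ exponentially, with all derivatives. Truncate both at distance $T$ and join them with a cutoff function. This gives a closed manifold $(X_T,g_T^0)$, made of two caps and a neck $[-T,T]\times S^1\times Y$. From now on $s$ is the coordinate of the neck.

\Def Metrics $g_T$ on $X_T$, defined for an unbounded set of $T$, form a {\em neck family} if
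\begin{itemize}
\item[(i)] $X_T$ is simply connected, $g_T$ has a parallel spinor, and $\|g_T-g_T^0\|_{C^i}\le C_ie^{-cT}$ for some $c>0$ and all $i$;
\item[(ii)] the first positive eigenvalue of $Y$ satisfies $\lambda_1(Y)\ge(4\pi/\ell)^2$;
\item[(iii)] each of $X_\pm$ carries a solution of $\Delta_Lh=0$ converging exponentially to $d\theta^2$.
\end{itemize}

The analogue of (iii) for $ds^2$ always holds. By the Fredholm theory on cylindrical ends \cite{LM}, there is a function $v$ on $X_\pm$ with $\Delta v=1$ which is exponentially asymptotic to a polynomial $\frac12s^2+as+b$. Since the Hessian intertwines $-\Delta$ and $\Delta_L$, the tensor $\nabla^2v$ is the required solution.

\begin{lem}\label{examples}
Each manifold in Theorem \ref{main} carries a neck family.
\end{lem}

\begin{proof}
We use the following gluing theorem. If two exponentially asymptotically cylindrical torsion-free $G_2$-structures have matching ends, then for large $T$ the glued structure becomes torsion-free after a perturbation which is $O(e^{-cT})$ in every $C^i$. See \cite[Theorem 5.34]{Ko} and \cite{No} for existence, and \cite[\S\S2.3, 6]{La} for the estimates. The perturbation is found by contraction, so it is invariant under any torus preserving the data. In cases (a) and (b) we apply the theorem to $T^3\times X_\pm$ and $S^1\times X_\pm$. The generators of the torus are then parallel, by Bochner's theorem, and the quotient metric on $X_T$ satisfies (i).

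In case (a), $X_\pm$ are two copies of the hyperk\"ahler resolution of $(\R\times S^1\times Y)/\pm1$ from \cite{BM}, with $Y$ a square torus of side $\ell/2$. They glue to K3 \cite[\S5]{CC}.

In case (b) one starts from a compact K\"ahler threefold $\bar V$ and a smooth anticanonical divisor $D$ with trivial normal bundle, such that $\bar V$ and $V=\bar V\setminus D$ are simply connected. Each K\"ahler class on $\bar V$ gives a Calabi--Yau metric on $V$ with cross-section $S^1\times D$ and $\ell=2\pi$ \cite{HHN}. We take $X_\pm=V$ and $Y=D$. Condition (ii) holds if the class is small.

In case (c), $X_\pm=S^1\times V_\pm$ for two such threefolds, and the gluing exchanges the two circles. By scaling the K\"ahler classes and the metrics we can prescribe the lengths of both circles while keeping the K3 surface $D$ fixed. Take lengths $\ell$ and $\ell/2$ with $\ell$ large, and let $Y$ be the product of the shorter circle with $D$. This gives (ii).

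It remains to check (iii). If $S^1$ is a factor of $X_\pm$, then $d\theta^2$ is parallel. Otherwise $X_\pm$, or its factor $V_\pm$, has a parallel complex structure $J$ with $J\partial_s=\pm\partial_\theta$ at infinity, and we take $\nabla^2v(J\cdot,J\cdot)$.
\end{proof}

The metrics of a neck family have uniformly bounded geometry. We need three further properties.

\begin{lem}\label{facts}
For a neck family there is $A\ge2$ such that the following hold for large $T$.
\begin{itemize}
\item[(1)] On functions, $1$-forms and symmetric $2$-tensors, $\Delta_L\ge0$, and its positive eigenvalues are at least $T^{-2A}$.
\item[(2)] Every symmetric $2$-tensor in $\ker\Delta_L$ is divergence free, has constant trace, and is tangent to a curve of Ricci-flat metrics.
\item[(3)] Given $q>0$, there is $e_X\in\ker\Delta_L$, uniformly bounded with all derivatives, such that on the neck $\nabla^i(e_X-ds^2/q+d\theta^2)=O(e^{-c(T-|s|)})$ for some $c>0$.
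\end{itemize}
\end{lem}

\begin{proof}
A parallel spinor embeds these bundles as parallel subbundles of a sum of bundles of forms, and identifies $\Delta_L$ with the Hodge Laplacian \cite{Wa,DWW}. Now $X_T$ is $CT$-bi-Lipschitz to a fixed manifold. Under such a change the positive Hodge eigenvalues change by at most a power of $CT$ \cite{Do}. This proves (1).

The trace and divergence of an element of $\ker\Delta_L$ are harmonic, and $b_1(X_T)=0$. The remaining assertion in (2) is the integrability theorem of \cite{Wa,AKWW}.

For (3), take the solutions on $X_\pm$ asymptotic to $ds^2/q-d\theta^2$ and join them in the middle of the neck. The result solves $\Delta_Lh=O(e^{-cT})$. By (1) and elliptic estimates it is exponentially close to its projection onto $\ker\Delta_L$.
\end{proof}

\section{Proof of Theorem 0.2}

We show that {\em in any neck family, $g_T$ has a bounce with the stated properties for all large $T$}. This gives the theorem, including openness. Indeed, Ricci-flat metrics near $g_T$ have parallel spinors \cite{Wa,AKWW}. If for arbitrarily large $T$ there were such metrics without a bounce arbitrarily close to $g_T$, we could choose them to form another neck family.

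Put $q=d-1\ge3$ and rescale so that $\ell=4\pi/q$. Then $\lambda_1(Y)\ge q^2\ge3q$. Constants $C$ will not depend on $T$, nor on the parameter $\tau$ below.

\medskip\noindent{\em The bubble.} The Schwarzschild manifold $\cS=\R^2\times S^{q+1}$ has the complete Ricci-flat metric
\[
g_\cS=F^{-1}dr^2+F\,d\theta^2+r^2\gamma,\qquad F=1-r^{-q},\quad r\ge1,
\]
where $\gamma$ is the unit round metric. Let $B=\cS\times Y$. Introduce $y\in\R^{d+1}$ with $\rho=|y|\ge4^{-1/q}$ and $r=\rho(1+\rho^{-q}/4)^{2/q}$. Then
\begin{equation}\label{iso}
g_B=g_0+\rho^{-q}e_0+O(\rho^{-2q}),\qquad g_0=|dy|^2+d\theta^2+g_Y,\qquad e_0=\tfrac1q|dy|^2-d\theta^2 .
\end{equation}
There are harmonic functions $v_i=y_i(1+O(\rho^{-q}))$ on $\cS$ (Section 3). The tensor $K=\nabla^2v_{d+1}$ satisfies $\Delta_LK=0$, and represents translation of the bubble in the last coordinate.

\medskip\noindent{\em The approximate solution.} Let $Z=\R^d\times X_T$ with its product metric $g_Z$. For $\tau\in[-\frac12,\frac12]$ put $y=(x,s-\tau T)$ on $\R^d$ times the neck. Let $M$ be obtained from $Z$ by replacing $\{\rho\le1\}$ with the corresponding part of $B$. Fix a cutoff function $\eta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\eta_a=\eta(\rho/a)$, extended by zero, and
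\[
\hat g=\eta_{T/8}\,g_B+(1-\eta_{T/8})\,g_Z .
\]
We restore the far field of the bubble by the method of images. The function
\[
U(x,s)=\sum_{n\in\mathbb Z}\Big(|(x,s-\tau T-4nT)|^{-q}+|(x,s+\tau T-2T-4nT)|^{-q}\Big)
\]
is harmonic on $\R^d\times[-T,T]$ except for the pole $\rho^{-q}$, and $\partial_sU=0$ at $s=\pm T$. Write $U_1=U-\rho^{-q}$. Choose $t:X_T\to[-T,T]$, with uniformly bounded derivatives, which is a monotone function of $s$ on the neck, equals $s$ for $|s|\le T-1$, and equals $\pm T$ on the caps. With $e_X$ from Lemma \ref{facts}, set
\[
e=\tfrac1q|dx|^2+e_X,\qquad k=(1-\eta_2)\big(U(x,t)-\eta_{T/8}\,\rho^{-q}\big)\,e .
\]
All these objects are $O(d)$-invariant, and we work only with invariant tensors.

\medskip\noindent{\em Solving modulo $K$.} We use the Bianchi gauge \cite{Bi}:
\[
\Phi(h):=2\Ric(\hat g+h)+2\delta^*_{\hat g+h}\cB_{\hat g}h=2\Ric(\hat g)+Ph+Q(h).
\]
Here $P$ is the Lichnerowicz Laplacian of $\hat g$, and $Q$ vanishes to second order at $h=0$. Put
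\[
K_c=\eta_2K,\qquad R=T^A,\qquad \ep=\frac1{10(A+2)} .
\]
In Section 4 we define Banach spaces $\cX,\cY$. We prove there that, for $f\in\cY$, the problem
\begin{equation}\label{lin}
Pu=f+\lambda K_c,\qquad \int\la u,K_c\ra=0
\end{equation}
has a unique solution $(u,\lambda)\in\cX\times\R$, with $\|u\|_\cX+|\lambda|\le C\|f\|_\cY$ (Lemma \ref{linear}). We also prove, for $h,h'$ small in $\cX$, that
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_\cY\le CT^2R^\ep\,(\|h\|_\cX+\|h'\|_\cX)\,\|h-h'\|_\cX
\end{equation}
(Lemma \ref{nonlinear}). Lemma \ref{error} gives
\begin{equation}\label{err}
\|k\|_\cX\le CT^{1/2+\ep-q},\qquad \|2\Ric(\hat g)+Pk\|_\cY\le CT^{\ep-q}.
\end{equation}
Since $q\ge3$, it follows that $\|\Phi(k)\|_\cY\le CT^{1/10-q}$. It also follows that $u\mapsto Q(k+u)$ has Lipschitz constant $O(T^{-2/5})$ on any ball of radius $O(T^{1/10-q})$. By the contraction principle there is a solution of
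\begin{equation}\label{sol}
\Phi(k+u)=\lambda(\tau)K_c,\qquad\int\la u,K_c\ra=0,\qquad\|u\|_\cX\le CT^{1/10-q},
\end{equation}
and it is unique in a ball of twice this radius. If $\tau_j\to\tau$, a subsequence of the solutions converges locally to a solution for $\tau$ with the same bound. By uniqueness, $\lambda$ is continuous in $\tau$.

\medskip\noindent{\em Balancing.} Lemma \ref{force} shows that, with a constant $c_0>0$,
\begin{equation}\label{bal}
T^{q+1}\lambda(\tau)=c_0\sum_{n\ge0}\Big((2n+1-\tau)^{-q-1}-(2n+1+\tau)^{-q-1}\Big)+o(1)
\end{equation}
as $T\to\infty$, uniformly in $\tau$. The sum is positive at $\tau=\frac12$ and negative at $\tau=-\frac12$. So for large $T$ there is a $\tau$ with $\lambda(\tau)=0$. Fix it, and put $h=k+u$ and $g=\hat g+h$. This metric is complete, and it is smooth by elliptic regularity. Membership of $h$ in $\cX$ implies \eqref{decay} with $\sigma=d-2-\ep$.

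To see that $g$ is Ricci-flat we argue as in \cite{FLW}. Put $\xi=\cB_{\hat g}h$, so that $\Ric(g)=-\delta^*_g\xi$. The Bianchi identity gives $\nabla^*\nabla\xi=\Ric(\xi)$, and hence
\[
\Delta|\xi|^2-\la\xi,\nabla|\xi|^2\ra=2|\nabla\xi|^2\ge0 .
\]
As $\xi$ tends to zero at infinity, the maximum principle gives $\xi=0$. Thus $\Ric(g)=0$.

\medskip\noindent{\em Topology and instability.} The set $Z\setminus\{\rho\le1\}$ is the complement of a tube of codimension $d+1$, so it is simply connected. Therefore $M$ is simply connected, and a spin structure on $M$ would agree on this set with that of $Z$. Along a circle $S^1\times\{\mathrm{pt}\}$ in the region $\rho=2$, take a $g_0$-parallel frame. The holonomy of $g_Z$ around the circle is close to the identity, and its lift fixes a spinor. So the frame lifts to a closed loop in the spin structure of $Z$. But the circle bounds a disc in $B$, and the frame differs by one full rotation from a frame that extends over the disc. Hence $M$ is not spin, and in particular it is not the product.

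Finally, $g\to g_B$ in $C^2$ on compact subsets of $B$ as $T\to\infty$. So the compactly supported negative direction of Lemma \ref{negative} persists. \qed

\section{Deformations of the Schwarzschild metric}

We need the decaying kernel of $\Delta_L$ on $\cS$. The corresponding Lorentzian mode analysis is due to Ishibashi and Kodama \cite{IK}. We give a direct Riemannian proof, whose static part linearizes an identity of the kind used by Israel \cite{Is}.

The functions $v_i$ have the form $f(r)y_i/\rho$, where $(r^{q+1}Ff')'=(q+1)r^{q-1}f$. The solution regular at $r=1$ is positive and increasing. At infinity the exponents are $1$ and $-q-1$, and the coefficients are power series in $r^{-q}$. This gives the expansion stated in Section 2, which can be differentiated. Consequently
\begin{equation}\label{K}
\nabla^iK=O(\rho^{-q-1-i}),\qquad \tr K=0,\qquad K_{\theta\theta}=\tfrac q2\,y_{d+1}\,\rho^{-q-2}+O(\rho^{-2q-1}).
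\end{equation}

The curvature operator of $\cS$ is diagonal. The sectional curvatures of the $(r,\theta)$-plane, the mixed planes and the spherical planes are $\frac12q(q+1)$, $-\frac12q$ and $1$, each multiplied by $r^{-q-2}$. Let
\[
E=\frac{(q+1)(F^{-1}dr^2+Fd\theta^2)-2r^2\gamma}{\sqrt{2(q+1)(q+3)}} .
\]
This is a trace-free tensor of unit length. It is parallel in the $r$ and $\theta$ directions, and $|\nabla E|^2=(q+3)F/r^2$. One has $2\mathring RE=q(q+3)r^{-q-2}E$, while $2\mathring R\le qr^{-q-2}$ on the trace-free tensors orthogonal to $E$. We also use
\begin{equation}\label{lap}
-\Delta r^{-a}=\big(a(q-a)+a^2r^{-q}\big)r^{-a-2}.
\end{equation}
Taking $a=q$ gives the Hardy inequality $\int F(\partial_r\psi)^2\ge q^2\int r^{-q-2}\psi^2$. Write a compactly supported trace-free tensor as $h=\psi E+h^\perp$. Discard the spherical derivatives, and apply the Hardy inequality to $\psi$ and $|h^\perp|$. The result is
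\begin{equation}\label{hardy}
\int\la\Delta_Lh,h\ra\ge\int\Big(F^{-1}(\partial_\theta\psi)^2-3qr^{-q-2}\psi^2+q(q-1)r^{-q-2}|h^\perp|^2\Big).
\end{equation}

\begin{prop}\label{kernel}
Let $q\ge3$. Let $h$ be a symmetric $2$-tensor on $\cS$ which tends to zero at infinity and satisfies $(\Delta_L+\mu)h=0$. If $\mu\ge3q$, then $h=0$. If $\mu=0$, then $h$ is a linear combination of the $\nabla^2v_i$.
\end{prop}

\begin{proof}
{\em Reduction to the static case.} We have $\Delta|h|\ge-Cr^{-q-2}|h|$. By \eqref{lap}, both $r^{-a}$, for $0<a<q$, and $1+r^{-1}$ are positive supersolutions for large $r$. Comparison and elliptic estimates give $|h|+|\nabla h|=O(r^{-a})$ for every $a<q$. Fix $a>\max(2,q/2)$. The maximum principle gives $\tr h=0$ and $\delta h=0$.

Multiply $h$ by cutoff functions at large radius and apply \eqref{hardy}. The cutoff errors tend to zero because $a>q/2$. If $\mu\ge3q$, we obtain $h=0$.

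Now let $\mu=0$. Let $\bar h$ be the average of $h$ over the rotations and reflections of $\theta$. The $E$-component $\psi$ of $h-\bar h$ has mean zero on each circle, so $\oint(\partial_\theta\psi)^2\ge\frac14q^2\oint\psi^2$. Since $4Fr^{-q}\le1$ and $q\ge3$, we have $q^2/(4F)>3qr^{-q-2}$ for $r>1$. So \eqref{hardy} gives $h=\bar h$.

\smallskip
{\em The lapse.} We can now write $g_\cS+\alpha h=N^2d\theta^2+\bar g$, and this metric has Ricci curvature $O(\alpha^2)$. We compute with $\bar g$ on $r>1$, modulo $O(\alpha^2)$. The static equations are $\Delta N=0$ and $\nabla^2N=N\Ric$. Put $w=|\nabla N|$. For $\alpha=0$ the level sets of $N$ are umbilic and $w$ is constant on them. Hence $|\nabla^2N|^2=\frac{q+2}{q+1}|\nabla w|^2$ modulo $O(\alpha^2)$, and Bochner's formula becomes
\[
w\,Lw=\frac{|\nabla w|^2}{q+1},\qquad L=\Delta-N^{-1}\la\nabla N,\nabla\,\cdot\,\ra .
\]
Thus $L$ annihilates $w^{q/(q+1)}$. It also annihilates $N^2$, and therefore
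\[
I=(2w/q)^{q/(q+1)}+N^2-1 .
\]
For $\alpha=0$ we have $I\equiv0$, so the derivative $\dot I$ at $\alpha=0$ satisfies $L\dot I=0$. Smoothness of $g_\cS+\alpha h$ forces $N=0$ and $w=2\pi/\ell=q/2$ at $r=1$, so $\dot I=0$ there. At infinity, $\dot I=O(|h|+r|\nabla h|)\to0$. By the maximum principle, $\dot I\equiv0$.

\smallskip
{\em The tensor $h$ is a Lie derivative.} Let $z$ be the distance from $\{r=1\}$, and let primes denote $\partial_z$. Subtract from $h$ the Lie derivative of $g_\cS$ along the smooth vector field $\dot N\,\nabla N/w^2$. This makes $\dot N=0$. It does not change $\dot I$, so the $zz$-component now vanishes as well. Next remove the mixed components with a vector field tangent to the spheres, found by integrating in $z$ from $z=0$. What remains is $r^2p(z)$, where $p(z)$ is a symmetric tensor on $S^{q+1}$, even in $z$.

The linearized equation $\Delta N=0$ gives $\tr p'=0$, and the Codazzi equation then gives $\delta p'=0$. Hence $p=L_\zeta\gamma+f\gamma+p_1(z)$, where $p_1(z)$ is transverse and trace free, and $\zeta,f$ do not depend on $z$. The spherical part of the linearized Einstein equation is
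\[
(Nr^{q+1}p')'=2Nr^{q-1}\mathcal Ep,
\]
where $\mathcal E$ is the linearization of $\Ric-q\gamma$ on the unit sphere. It annihilates $L_\zeta\gamma$, and $2\mathcal Ep_1=(\nabla^*\nabla+2)p_1$. Taking the trace gives $\Delta f+(q+1)f=0$. So $f\gamma=-\nabla^2f$ is also a Lie derivative, and
\[
(Nr^{q+1}p_1')'=Nr^{q-1}(\nabla^*\nabla+2)p_1 .
\]
It follows that $\|p_1(z)\|_{L^2(\gamma)}$ is nondecreasing. But $p_1$ is the transverse trace-free part of the spherical block of $r^{-2}h$, since our Lie derivatives contribute nothing to that part. So it tends to zero, and $p_1=0$. We have shown that $h=\delta^*\xi$, with $\xi$ smooth and invariant under the rotations and reflections of $\theta$.

\smallskip
{\em The vector field.} The equation $\cB h=0$ says that $\nabla^*\nabla\xi=0$. Schematically, $\nabla^2\xi=\mathrm{Rm}*\xi+\nabla h$. Integration along radial geodesics gives $\xi=O(r)$ and $\nabla\xi=O(1)$, and then $\nabla^2\xi=O(r^{-a})$. Since $a>2$, we get $\xi=\Omega y+b+o(1)$ in the coordinates $y$. The matrix $\Omega$ is skew because $h$ decays. Subtract the Killing field $\Omega y$ and the field $\sum b_i\nabla v_i$. The remainder is harmonic and tends to zero, so it vanishes. Hence $h=\sum b_i\nabla^2v_i$.
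\end{proof}

\begin{coro}\label{kerB}
An $O(d)$-invariant solution of $\Delta_Lh=0$ on $B$ which tends to zero at infinity is a multiple of $K$.
\end{coro}

\begin{proof}
Expand $h$ in eigensections of $\Delta_L$ on $Y$. The eigenvalues $\mu$ are nonnegative, because $Y$ has a parallel spinor. Components with a leg along $Y$ give decaying functions or $1$-forms on $\cS$ annihilated by $\nabla^*\nabla+\mu$, and these vanish. The other components are covered by Proposition \ref{kernel}, since $\lambda_1(Y)\ge3q$.
\end{proof}

The following instability is well known \cite{GPY,De}.

\begin{lem}\label{negative}
There is a compactly supported $h$ on $B$ with $\int\la\Delta_Lh,h\ra<0$.
\end{lem}

\begin{proof}
For $h=r^{-q}E$ the quadratic form is a positive multiple of
\[
\int_1^\infty\big((q^2+q+3)F-q(q+3)r^{-q}\big)r^{-q-1}\,dr=\frac{3-2q}{2q}<0 .
\]
Cut $h$ off at a large radius.
\end{proof}

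\section{Analysis on the fibered end}

On $Z$ the Lichnerowicz Laplacian is $P_Z=-\Delta_x+\mathcal A$. Here $\mathcal A$ acts along $X_T$, on the functions, $1$-forms and symmetric tensors that make up a symmetric tensor on $Z$. Let $\cK=\ker\mathcal A$, regarded as a space of tensors independent of $x$, and let $\Pi$ be the fiberwise $L^2$ projection onto it. By Lemma \ref{facts}, $\mathcal A\ge R^{-2}$ on $\cK^\perp$. Note that $e\in\cK$.

On $Z$, $M$ or $B$, let $\|h\|_{j,x}$ be the $H^j$ norm over the {\em slab} of points whose $\R^d$-coordinate is within distance $1$ of $x$. Because the geometry is bounded, interior elliptic estimates and Sobolev product estimates hold on slabs with uniform constants, by summing the local ones. They involve slightly wider slabs, which changes the norms below only by bounded factors. Fix an integer $l>\dim M$, and put
\[
\la x\ra=1+|x|,\qquad W=\la x\ra^{-\ep}(1+|x|/T)^{-(d-2-2\ep)},\qquad \vartheta=1+|x|/R .
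\]
Define
\begin{align*}
\|h\|_\cX&=\sup_x\frac{\|h\|_{l+2,x}}{W}+\sup_{|x|\ge R}\frac{\vartheta}{W}\inf_{\kappa\in\cK}\|h-\kappa\|_{l+2,x},\\
\|f\|_\cY&=\sup_x\frac{\la x\ra^2}{W\vartheta}\|f\|_{l,x}+\sup_{|x|\ge R}\frac{\la x\ra^2}{W}\|\Pi f\|_{0,x}.
\end{align*}
Let $\|f\|_{\cY_0}$ be the second norm with $l=0$, and put $[h]=\sup_xW^{-1}\|h\|_{0,x}$. The terms involving $\cK$ are needed for $d=4$. There a general quadratic expression in $h$ decays too slowly, and we must use the integrability of Ricci-flat deformations.

\begin{lem}\label{product}
Let $P_Zu=f$ on $\{|x|\le T'\}\subset Z$. Assume that $u=0$ on the boundary if $T'<\infty$, and that $[u]<\infty$ if $T'=\infty$. Then $[u]\le C\|f\|_{\cY_0}$, with $C$ independent of $T'$. If $T'=\infty$, then also
\[
\inf_{\kappa\in\cK}\|u-\kappa\|_{0,x}\le CW\vartheta^{-1}\|f\|_{\cY_0}.
\]
\end{lem}

\begin{proof}
Let $|\cdot|$ denote the $L^2$ norm on a fiber, a function of $x$. Kato's inequality gives
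\[
-\Delta_x|\Pi u|\le|\Pi f|,\qquad(-\Delta_x+R^{-2})|(1-\Pi)u|\le|f| .
\]
By the maximum principle, $|\Pi u|\le\Gamma*|\Pi f|$ and $|(1-\Pi)u|\le\Gamma_R*|f|$. Here $\Gamma$ and $\Gamma_R$ are the fundamental solutions of the two operators. They satisfy $\Gamma_R\le C|x|^{2-d}e^{-|x|/2R}$ and $\int\Gamma_R=R^2$.

For $|x'|\ge|x|$, the ratio $W(x')/W(x)$ lies between $(\la x\ra/\la x'\ra)^{d-2-\ep}$ and $(\la x\ra/\la x'\ra)^\ep$. Splitting the convolution integrals at $|x'|=|x|/2$ and $|x'|=2|x|$, and at $|x'|=2R$ when $|x|\le R$, one finds
\[
\Gamma*\frac{W}{\la x\ra^2}\le CW,\qquad |\nabla\Gamma|*\frac{W}{\la x\ra^2}\le\frac{CW}{\la x\ra},\qquad\Gamma_R*\frac{W\vartheta}{\la x\ra^2}\le\frac{CW}{\vartheta}.
\]
The kernels are locally integrable, so by Young's inequality the same bounds hold for $L^2$ norms on unit balls. This proves the first claim. If $T'=\infty$, then $\Pi u=\Gamma*\Pi f$. Take for $\kappa$ the mean of $\Pi u$ over the ball about $x$. The second claim follows from the Poincar\'e inequality and $\vartheta\le\la x\ra$.
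\end{proof}

\begin{lem}\label{linear}
For large $T$ and $f\in\cY$, problem \eqref{lin} has a unique solution in $\cX\times\R$, and $\|u\|_\cX+|\lambda|\le C\|f\|_\cY$.
\end{lem}

\begin{proof}
Consider \eqref{lin} on $\{|x|\le T'\}\subset M$, where $4R\le T'\le\infty$, with the boundary conditions of Lemma \ref{product}. We claim that
\begin{equation}\label{apriori}
[u]+|\lambda|\le C\|f\|_{\cY_0}.
\end{equation}
Let $\chi=1-\eta_a$, with $a\ge4$ fixed. Then $\chi u$ is a tensor on $Z$, and
\begin{equation}\label{cut}
P_Z(\chi u)=\chi f+[P,\chi]u+(P_Z-P)(\chi u).
\end{equation}
The coefficients of $P_Z-P$ are $O(\rho^{-q})$ and vanish outside $\{\rho\le T/4\}$. On the support of $\chi$ we have $\la x\ra^2\rho^{-q}\le C/a$. So, by elliptic estimates, the last term of \eqref{cut} has $\cY_0$ norm at most $Ca^{-1}([u]+|\lambda|+\|f\|_{\cY_0})$. Choose $a$ large, independently of $T$, and apply Lemma \ref{product}. We obtain
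\begin{equation}\label{semi}
[u]\le C\big(\|f\|_{\cY_0}+|\lambda|+\|u\|_{L^2(\rho\le3a)}\big).
\end{equation}

If \eqref{apriori} fails, there is a sequence with $T\to\infty$, $[u]+|\lambda|=1$ and $\|f\|_{\cY_0}\to0$. A subsequence converges in $L^2_{loc}(B)$ to an invariant solution of
\[
\Delta_Lu=\lambda K_c,\qquad\int\la u,K_c\ra=0,\qquad\|u\|_{0,x}\le\la x\ra^{-\ep}.
\]
By \eqref{semi}, $(u,\lambda)\ne0$. Pair the equation with $\eta_bK$. By \eqref{K} and Cauchy--Schwarz on slabs, the left side gives $O(b^{-q-3}b^{d+1/2})=O(b^{-3/2})$. Letting $b\to\infty$ shows that $\lambda=0$. The slab bound and elliptic estimates imply that $u$ tends to zero at infinity, both as $|x|\to\infty$ and along each slab. By Corollary \ref{kerB} and the orthogonality condition, $u=0$. This contradiction proves \eqref{apriori}, and with it uniqueness.

For finite $T'$ the problem is Fredholm of index zero, because $P$ is elliptic and formally self-adjoint. It is therefore solvable. Letting $T'\to\infty$ gives a solution on $M$ satisfying \eqref{apriori}. Now apply the second part of Lemma \ref{product} to \eqref{cut}. Elliptic estimates for $u$, and for $u-\kappa$ on the slabs with $|x|\ge R$, give the bound in $\cX$.
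\end{proof}

\begin{lem}\label{nonlinear}
Estimate \eqref{quad} holds.
\end{lem}

\begin{proof}
Let $Q_2$ be the symmetric bilinear form giving the quadratic part of $Q$ on $Z$. We first show that
\begin{equation}\label{unob}
\Pi Q_2(\kappa,\kappa')=0\qquad\text{for }\kappa,\kappa'\in\cK .
\end{equation}
An element $\kappa$ is the sum of a constant tensor on $\R^d$ and an element of $\ker\Delta_L$ on $X_T$. By Lemma \ref{facts}, $\cB\kappa=0$, and there is a curve $g_Z+\alpha\kappa+\alpha^2\kappa_2+\cdots$ of Ricci-flat product metrics. Along this curve $\Phi$ consists of the gauge term alone. The coefficient of $\alpha^2$ gives
\[
\mathcal A\kappa_2+Q_2(\kappa,\kappa)=\delta^*\xi
\]
for some $\xi$ independent of $x$. Both $\mathcal A\kappa_2$ and $\delta^*\xi$ are orthogonal to $\cK$, whose elements are divergence free. Polarization gives \eqref{unob}.

Put $\Lambda=(\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX$. The product estimates give $\|Q(h)-Q(h')\|_{l,x}\le CW^2\Lambda$. On a slab with $|x|\ge R$, the quadratic part of this difference is $Q_2(h+h',h-h')$. Write each argument as an element of $\cK$ plus a remainder which is smaller by the factor $\vartheta^{-1}$. Then \eqref{unob} gives
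\[
\|\Pi(Q(h)-Q(h'))\|_{0,x}\le C(W^2\vartheta^{-1}+W^3)\Lambda ,
\]
where $W^3$ accounts for the terms of higher order. Since $d\ge4$, we have $W\la x\ra^2\le CT^2\la x\ra^\ep$ and $W\la x\ra\le CT$. Hence $W\la x\ra^2\vartheta^{-1}+W^2\la x\ra^2\le CT^2R^\ep$, which proves \eqref{quad}.
\end{proof}

\section{Computation of the force}

The function $T^qU$ depends only on $x/T$, $s/T$ and $\tau$. It is periodic in $s$, so for large $|x|$ we can expand it in a Fourier series. This gives, on $\R^d\times[-T,T]$,
\begin{equation}\label{U}
\nabla^i(U-\eta_{T/8}\rho^{-q})=O\big(T^{-q-i}(1+|x|/T)^{2-d-i}\big).
\end{equation}
On $\{\rho\ge T/4\}$ it also gives $\nabla^i\partial_sU=O(T^{-q-1-i}e^{-|x|/T})$. Since $\partial_sU$ vanishes at $s=\pm T$, we have there
\begin{equation}\label{Us}
\nabla^i\partial_sU=O\big((1+T-|s|)\,T^{-q-2}e^{-|x|/T}\big).
\end{equation}

\begin{lem}\label{error}
The estimates \eqref{err} hold.
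\end{lem}

\begin{proof}
A slab has volume $O(T)$, so \eqref{U} bounds the first term of $\|k\|_\cX$ by $CT^{1/2+\ep-q}$. For the second term, compare $k$ on the slab about $x$ with $U(x,0)e\in\cK$. By \eqref{U} this gains a factor $T/|x|\le2/\vartheta$.

On $\{\rho\le T/4\}$, the differences $g_Z-g_0$ and $e-e_0$ are exponentially small in $T$. For any function $\phi(y)$ we have, with respect to $g_0$,
\[
\cB(\phi e_0)=0,\qquad\Delta_L(\phi e_0)=-(\Delta\phi)e_0 .
\]
The Ricci tensor of $\hat g$ vanishes off the annulus $T/8\le\rho\le T/4$. On the annulus, \eqref{iso} gives
\[
2\Ric(\hat g)=-\Delta(\eta_{T/8}\rho^{-q})\,e_0+O(T^{-2q}).
\]
On the other hand $k=O(T^{-q})$, and the coefficients of $P$ differ from those for $g_0$ by $O(\rho^{-q})$. So on $\{\rho\le T/4\}$,
\[
Pk=\Delta(\eta_{T/8}\rho^{-q})\,e_0+O(T^{-q}\rho^{-q}).
\]
The leading terms cancel. The remainder, with its derivatives, has slab norms $O(T^{-q}\la x\ra^{1/2-q})$. Its $\cY$ norm is $O(T^{-q})$, because $q\ge3$.

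Outside this region $\hat g=g_Z$ and $k=U(x,t)e$. Since $U$ is harmonic and $\mathcal Ae=0$,
\[
Pk=-\big(\partial_s^2U\,(|dt|^2-1)+\partial_sU\,\Delta t\big)e-2\,\partial_sU\,\nabla_{\nabla t}e .
\]
The factors $|dt|^2-1$, $\Delta t$ and $\nabla e$ are $O(e^{-c(T-|t|)})$, with all derivatives. By \eqref{Us}, the slab norms of $Pk$ are $O(T^{-q-2}e^{-|x|/T})$. The $\cY$ norm is therefore $O(T^{\ep-q})$.
\end{proof}

\begin{lem}\label{force}
The number $\lambda(\tau)$ in \eqref{sol} satisfies \eqref{bal}.
\end{lem}

\begin{proof}
Put $\zeta=\eta_{T/16}$. On its support $\hat g=g_B$. Pair \eqref{sol} with $\zeta K$ and integrate by parts:
\begin{equation}\label{pair}
\lambda\int\la K_c,K\ra=\int\la k,P(\zeta K)\ra+\int\la u,P(\zeta K)\ra+\int\la Q(k+u),\zeta K\ra .
\end{equation}
The tensor $P(\zeta K)=-(\Delta\zeta)K-2\nabla_{\nabla\zeta}K$ is $O(T^{-q-3})$, and is supported in the annulus $\mathcal N=\{T/16\le\rho\le T/8\}$. By Cauchy--Schwarz on slabs, the second term on the right of \eqref{pair} is at most
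\[
CT^{-q-3}\,T^{d+1/2}\,\|u\|_\cX=O(T^{-q-7/5}).
\]
The $L^1$ norm of $Q(h)$ on a slab is at most $C\|h\|_{2,x}^2$, and $|K|\le C\la x\ra^{-d}$. So the third term is at most
\[
C\|k+u\|_\cX^2\int_{\R^d}\la x\ra^{-d}W^2\,dx=O(T^{1+2\ep-2q}).
\]
Both are $o(T^{-q-1})$.

On $\mathcal N$ we have $k=U_1e_0$ up to an exponentially small error, and $U_1=O(T^{-q})$. By \eqref{K},
\[
\la K,e_0\ra=\phi+O(\rho^{-2q-1}),\qquad\phi=\frac{q+1}{2q}\,\partial_{d+1}\rho^{-q},
\]
and this can be differentiated. Hence the first term on the right of \eqref{pair} is
\[
-\ell\,vol(Y)\int_{\mathcal N}U_1\,\Delta(\zeta\phi)\,dy+o(T^{-q-1}).
\]
As a distribution on $\R^{d+1}$, $\Delta(\zeta\phi)$ is the sum of its smooth part on $\mathcal N$ and the dipole $-\frac{q+1}2|S^{q+1}|\,\partial_{d+1}\delta_0$. It annihilates $U_1$, which is harmonic on $\{\rho<T\}$. Therefore
\[
\lambda\int\la K_c,K\ra=\frac{q+1}2\,|S^{q+1}|\,\ell\,vol(Y)\;\partial_sU_1\big|_{y=0}+o(T^{-q-1}).
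\]
The integral on the left is a positive constant. The images at $y_{d+1}=4nT$, $n\ne0$, cancel in pairs. The others lie at $y_{d+1}=2T(2n+1-\tau)$ and $y_{d+1}=-2T(2n+1+\tau)$, $n\ge0$. So
\[
\partial_sU_1\big|_{y=0}=q\,(2T)^{-q-1}\sum_{n\ge0}\Big((2n+1-\tau)^{-q-1}-(2n+1+\tau)^{-q-1}\Big),
\]
which proves \eqref{bal}.
\end{proof}

\section{Zero energy solutions}

The relation of a bounce to vacuum decay comes from its equator.

\begin{coro}
In each bounce of Theorem \ref{main}, the hypersurface $M_0=\{x_d=0\}$ is complete, totally geodesic and scalar flat. It is asymptotic to $\R^{d-1}\times X$, has mass zero, and is not the product.
\end{coro}

\begin{proof}
The hypersurface $M_0$ is the fixed set of a reflection, so it is totally geodesic. It is scalar flat by the Gauss equation. By \eqref{decay}, the integral in \eqref{mass} is $O(a^{d-2}a^{-\sigma-1})$, which tends to zero. The argument of Section 2 shows that $M_0$ is not spin.
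\end{proof}

The fall-off \eqref{decay} gains a power for Euclidean derivatives but not for derivatives along $X$, whereas \cite{D} requires a gain for both. This is because the bubble excites the moduli of $X$, through the tensor $e$.

Away from the fixed set of $O(d)$, the bounce is a warped product with fiber $S^{d-1}$. Replacing this sphere by de Sitter space gives an exact Lorentzian vacuum solution. It is the development of $M_0$ outside the light cone of the center, and in it the surface where the circle closes up expands with constant acceleration, as in \cite{Wi}. The fixed set itself is the disjoint union of the two closed manifolds obtained from $X_\pm$ by filling in their ends with $D^2\times Y$. So at the center of the bubble the internal space has split in two. In case (b), the Calabi--Yau threefold has come apart into two copies of the threefold $\bar V$ from which it was built.

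We have not determined the Morse index of these bounces, and we do not claim that they have the least action. The open sets in Theorem \ref{main} consist of metrics with a long neck. Whether every metric of special holonomy has a bounce remains open.

\end{document}
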